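\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{ass}{Assumption}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\defect}{def}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\softO}{\widetilde{\mathcal{O}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\net}{\mathcal{N}}
\newcommand{\match}{\mathcal{M}}

\title{A geodesic interior-point method for stable marriage\\
in $\softO(\sqrt n)$ parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm that finds the man-optimal stable
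matching among $n$ agents with $m$ acceptable pairs in time
$\softO(\min\{\sqrt n, m^{1/3}\})$, using polynomially many processors. The
best previous bound, due to Feder, Megiddo and Plotkin (1994), is
$\softO(\sqrt m)$, which is no better than linear in $n$ for complete
preference lists. Our algorithm follows a central path with geodesic updates,
stops far from its end, and rounds to a point that violates few equations. It
then repairs each violation in polylogarithmic time. The same bound holds for
stable roommates and for the lexicographically first maximal matching.
Comparator circuits with $m$ gates are evaluated in time $\softO(m^{1/3})$.
\end{abstract}

\section*{Introduction}
Let $G$ denote a bipartite graph with $m$ edges and $n$ vertices, none of them
isolated. The vertices are called \emph{agents}, the two sides are called
\emph{men} and \emph{women}, and each agent strictly ranks its neighbors. A
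matching $\match$ is \emph{stable} if
\begin{equation}\label{eq:stable}
 \text{every edge outside $\match$ has an endpoint that is matched in $\match$
 to someone it ranks higher.}
\end{equation}
Gale and Shapley~\cite{gs} showed that a stable matching exists, and that one of
them, the \emph{man-optimal} matching, is best for all men simultaneously. This
paper studies how quickly it can be found in parallel. Throughout, \emph{time}
means time on a deterministic PRAM with $m^{\bigO(1)}$ processors and
$\bigO(\log m)$-bit words, and $\softO$ hides powers of $\log m$.

\paragraph{Parallel algorithms for stable matching}
The Gale--Shapley algorithm can need order $n^2$ rounds even if all free men
propose at once. Finding an efficient parallel algorithm is one of the open
problems of Gusfield and Irving~\cite{gi}; see~\cite{manlove} for its history.
Mayr and Subramanian~\cite{ms,sub} and Feder~\cite{feder} recast stable matchings
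as fixed points of networks of comparators. The associated decision problems
are complete for the class $\mathsf{CC}$ defined by comparator circuits, as is
the lexicographically first maximal matching problem. This class is conjectured
to be incomparable with $\mathsf{NC}$~\cite{cfl}.

The fastest known algorithm is that of Feder, Megiddo and Plotkin~\cite{fmp}.
It writes the fixed-point equations as a linear program, applies an
interior-point method (IPM), and takes time $\softO(\sqrt m)$. The square root
is the usual iteration bound of IPMs. For complete lists it gives $\softO(n)$.
To our knowledge, it has remained open whether time $n^{1-c}$, or time
$m^{1/2-c}$, is possible for some $c>0$. We answer both questions by achieving
time
\begin{equation}\label{eq:bound}
 \softO\big(\min\{\sqrt n,\; m^{1/3}\}\big).
\end{equation}
For complete lists, this is a quadratic improvement. We do not decide whether
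the problem is in $\mathsf{NC}$.

\paragraph{Geodesic updates}
Our starting point is the geodesic IPM of Permenter~\cite{permenter}. That
method represents a complementary pair by $w$ and $w^{-1}$, so that
complementarity always holds, and it corrects the linear constraints with Newton
updates $w \leftarrow w\exp(d)$. Its analysis bounds the distance between two
points of the central path without knowing either of them. We keep this plan
and make two changes. First, we measure $\log w$ in the maximum norm. Comparator
networks obey a maximum principle, so in this norm the path has a speed that is
independent of $m$. Second, we replace the pair $(w,w^{-1})$ with
\begin{equation}\label{eq:curve}
 x = \mu w + \log(1+w), \qquad s = \mu w^{-1} + \log(1+w^{-1}).
\end{equation}
The logarithmic terms keep the Newton steps long when $\mu$ is small. Their
contribution to the duality gap telescopes along each preference list, which is
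how $n$ takes the place of $m$.

\paragraph{Splitting and repair}
After $\softO(t)$ Newton steps, we can round to a Boolean point that violates
only $\softO(t+\min\{n/t,\,m/t^2\})$ fixed-point equations. No fast way is known
to remove even one violation from such a point, since doing so can trigger a
chain of order $m$ proposals. We show that it takes polylogarithmic time if one
also knows the \emph{rotations} of the network and their order. To obtain them,
we use the rounded point to cut the network into two parts, which we solve
recursively. The terms $\mu w^{\pm1}$ in~\eqref{eq:curve} force this cut to be
balanced. Optimizing $t$ gives~\eqref{eq:bound}.

\paragraph{Relationship with earlier work}
The network model, and the description of all fixed points by a 2-CNF formula,
come from~\cite{ms,sub,feder}. Rotations were introduced by Irving and
Leather~\cite{il}. The use of IPMs for sublinear parallel time goes back
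to~\cite{gpst}, and early termination followed by combinatorial repair is
familiar from maximum flow~\cite{madry}. Smoothing of complementarity conditions
by $\log(1+\exp(\cdot))$ appears in~\cite{cm}, and Newton steps confined to a
log-domain box appear in~\cite{cmtv}. Our rounding inequality is in the spirit
of the link between monotonicity, conservation and contraction
in~\cite{ct}; for threshold rounding of \emph{exact} fractional stable matchings,
see~\cite{ts}. The repair step uses lexicographic search in acyclic
digraphs~\cite{dk} and loop erasure as in cycle popping~\cite{wilson}. Recently,
Ma, V\'egh and Vladu~\cite{mvv} also improved a classical IPM bound by a change
of norm. Their result concerns the dependence on the handicap of a
complementarity problem, while ours concerns the dependence on dimension.

\paragraph{Outline}
Section~\ref{sec:geo} defines comparator networks and their central path, and
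shows how to track it. Section~\ref{sec:alg} states the algorithm and derives
its running time from a splitting lemma and a repair lemma. These are proved in
Sections~\ref{sec:split} and~\ref{sec:repair}. Section~\ref{sec:app} applies the
algorithm to stable marriage and related problems. The appendix contains scalar
estimates and a discussion of precision.

\section{Geodesic updates for comparator networks}\label{sec:geo}
A \emph{network} $\net$ consists of $k$ \emph{gates} and a set $E$ of $2k$
\emph{wires}. Each gate has two input ports and two output ports, the latter
called \emph{high} and \emph{low}. Each wire leads from an output port, its
\emph{tail}, to an input port, its \emph{head}, and each port belongs to exactly
one wire. Directed cycles are allowed. A wire is high or low according to its
tail. When discussing a gate, we write $a,b$ for its input wires and $h,l$ for
its high and low output wires. The \emph{sorting map} $S:\R^E\to\R^E$ is given
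at each gate by
\[
 S(v)_h=\max\{v_a,v_b\},\qquad S(v)_l=\min\{v_a,v_b\}.
\]
Thus $v$ lists values at heads and $S(v)$ lists values at tails.

\begin{defn}
A \emph{ranking} of $\net$ is a vector $\rho\in\R^E$ such that $S(\rho)=\rho$
and $\rho_a\ne\rho_b$ at every gate. The \emph{index} $\nu(\net)$ is the number
of gates with two high inputs.
\end{defn}
\noindent Since exactly $k$ wires are low, $\nu(\net)$ is also the number of gates
with two low inputs. Only the order of the entries of a ranking matters, so we
store them as integers of size $\bigO(k)$. One ranking describes all Boolean
fixed points.

\begin{lem}\label{lem:cnf}
Let $\rho$ be a ranking, and name the inputs of each gate so that
$\rho_a>\rho_b$. Then $z\in\{\pm1\}^E$ satisfies $S(z)=z$ if and only if
$z_h=z_a\ge z_b=z_l$ at every gate.
\begin{proof}
Sufficiency is clear. Suppose that $S(z)=z$. At every gate,
$\rho_hz_h+\rho_lz_l\ge\rho_az_a+\rho_bz_b$, with equality only if $z_a\ge z_b$.
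Both sides sum over the gates to $\langle\rho,z\rangle$, so equality always holds.
\end{proof}
\end{lem}

Our goal is therefore to compute a ranking. We fix the following parameters,
where $C_0$ is a large absolute constant.
\begin{ass}\label{ass:par}
The integer $m$ exceeds an absolute constant, and all networks have at most $m$
gates. We set $\eta:=m^{-5}$ and $\Lambda:=5\log(4/\eta)$. The integer $t$
satisfies $C_0\Lambda^3\le t\le m$. For a network with $k\ge1$ gates, we set
$\mu:=\min\{1,t^3/k\}$.
\end{ass}
\noindent Note that $\mu\ge 1/m>\eta$ and $1\le\mu k\le t^3$.

\subsection{Complementary pairs}
For $0<\lambda\le1$, let $g_\lambda(u):=\lambda\exp(u)+\log(1+\exp(u))$.
The pair~\eqref{eq:curve} is $(g_\mu(u),g_\mu(-u))$ for $u=\log w$. The difference
\begin{equation}\label{eq:delta}
 \Delta=g_\lambda(u)-g_\lambda(-u)=u+2\lambda\sinh u
\end{equation}
is an increasing bijection of $\R$ with slope at least one. We can hence define
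functions of $\Delta$ by
\[
 p_\lambda(\Delta):=g_\lambda(u),\qquad
 r_\lambda(\Delta):=p_\lambda(-|\Delta|),\qquad
 \kappa_\lambda(\Delta):=p_\lambda(\Delta)p_\lambda(-\Delta).
\]
Here $p_\lambda(\Delta)=\max\{\Delta,0\}+r_\lambda(\Delta)$ is a smoothed positive
part, and $\kappa_\lambda=(|\Delta|+r_\lambda)r_\lambda$ is the complementarity
product. The next lemma is proved in Appendix~\ref{sec:appendix}.

\begin{lem}\label{lem:scalar}
For $0<\lambda\le1$, the following statements hold.
\begin{enumerate}[label=(\alph*)]
\item $p_\lambda$ is convex and $0<p_\lambda'<1$.
\item $0<r_\lambda\le2$ and $\lambda/2\le\kappa_\lambda\le4$.
\item $\kappa_\lambda(\Delta)\le4\lambda$ whenever $|\Delta|\ge5\log(4/\lambda)$.
\item $0<g_\lambda''\le g_\lambda'$ and
 $\lambda/2\le g_\lambda'(u)g_\lambda'(-u)\le4$.
\end{enumerate}
\end{lem}

\subsection{The central path}
A \emph{pinning} is a vector $\sigma\in\{-1,0,1\}^E$. A wire $e$ is \emph{free} if
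$\sigma_e=0$ and is otherwise \emph{pinned} to $\sigma_e$. For $\tau\ge0$, we use
the following smoothed projection onto $[-\tau,\tau]$:
\[
 c_\tau(y):=y-p_\eta(y-\tau)+p_\eta(-y-\tau)=p_\eta(y+\tau)-p_\eta(y-\tau)-\tau .
\]
The \emph{central path} of $(\net,\sigma)$ consists of the head values $v(\tau)$
and tail values $y(\tau)$ that solve
\begin{equation}\label{eq:path}
\begin{aligned}
 &y_h=v_b+p_\mu(v_a-v_b),\quad y_l=v_a-p_\mu(v_a-v_b)&&\text{at each gate},\\
 &v_e=(1-\eta)\,c_\tau(y_e)&&\text{on each free wire},\\
 &v_e=\tau\sigma_e&&\text{on each pinned wire}.
\end{aligned}
\end{equation}
The first line says that $y_h=\max\{v_a,v_b\}+r$ and $y_l=\min\{v_a,v_b\}-r$, where
$r=r_\mu(v_a-v_b)$. In particular, each gate preserves the sum of its values. The
path has bounded speed, whatever the size of the network.

\begin{prop}\label{prop:speed}
The equations~\eqref{eq:path} have a unique solution for each $\tau\ge0$.
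Further, $v(0)=0$, and both $\|v(\tau)-v(\tau')\|_\infty$ and
$\|y(\tau)-y(\tau')\|_\infty$ are at most $|\tau-\tau'|$.
\begin{proof}
The partial derivatives of $y_h$ with respect to $v_a$ and $v_b$ are positive and
sum to one, and likewise for $y_l$. Hence $v\mapsto y$ is nonexpansive in the
maximum norm. With $A=p_\eta'(y+\tau)$ and $B=p_\eta'(y-\tau)$, we have
$|\partial_yc|+|\partial_\tau c|=|A-B|+|A+B-1|\le1$. So
\begin{equation}\label{eq:clip}
 |c_\tau(y)-c_{\tau'}(y')|\le\max\{|y-y'|,|\tau-\tau'|\}.
\end{equation}
Thus $v(\tau)$ is the fixed point of a $(1-\eta)$-contraction, and $v(0)=0$
because $c_0=0$. Finally, $D=\|v(\tau)-v(\tau')\|_\infty$ satisfies
$D\le\max\{(1-\eta)D,|\tau-\tau'|\}$, which gives $D\le|\tau-\tau'|$.
\end{proof}
\end{prop}

We next write~\eqref{eq:path} as a complementarity problem. Introduce a pair
$(x,s)$ for each gate and two pairs $(x_1,s_1)$, $(x_2,s_2)$ for each free wire,
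subject to the linear equations
\begin{equation}\label{eq:linear}
\begin{aligned}
 &x-s=v_a-v_b,\quad y_h=v_b+x,\quad y_l=v_a-x&&\text{(gates)},\\
 &x_1-s_1=y_e-\tau,\quad x_2-s_2=-y_e-\tau,\quad
   v_e=(1-\eta)(y_e-x_1+x_2)&&\text{(free wires)},\\
 &v_e=\tau\sigma_e&&\text{(pinned wires)}.
\end{aligned}
\end{equation}
Collect the at most $5k$ pairs into vectors $x$ and $s$. Because of the factor
$1-\eta$, these equations determine $v$, $y$ and $s$ as linear functions of
$(x,\tau)$, with coefficients of size $\bigO(1/\eta)$. Write $s=Mx+\tau q$. Let
$g$ act on vectors coordinatewise, as $g_\mu$ on the coordinates of gates and as
$g_\eta$ on those of wires. The central path then gives a solution
$\hat u(\tau)$ of
\begin{equation}\label{eq:lcp}
 g(-u)=Mg(u)+\tau q .
\end{equation}
Each difference $x_i-s_i$ is $2$-Lipschitz in $\tau$ by
Proposition~\ref{prop:speed}. So~\eqref{eq:delta} gives
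\begin{equation}\label{eq:uspeed}
 \|\hat u(\tau)-\hat u(\tau')\|_\infty\le2|\tau-\tau'|.
\end{equation}
The following inequality plays the role of primal-dual orthogonality
in~\cite{permenter}.

\begin{lem}\label{lem:monotone}
For all $x$, we have $\langle x,Mx\rangle\ge0$.
\begin{proof}
Take $\tau=0$ in~\eqref{eq:linear}. At a gate, $2xs=y_h^2+y_l^2-v_a^2-v_b^2$. On a
free wire,
\[
 2(x_1s_1+x_2s_2)=(y_e-x_1+x_2)^2-y_e^2+(x_1+x_2)^2\ge v_e^2-y_e^2 .
\]
On a pinned wire, $0\ge v_e^2-y_e^2$. The right-hand sides sum to zero.
\end{proof}
\end{lem}

\subsection{Newton direction}
Fix $\tau$ and a base point $\bar u$. Let $\alpha:=g'(\bar u)$ and
$\beta:=g'(-\bar u)$; products of vectors are coordinatewise. The \emph{Newton
direction} at $u$ is the solution $d$ of
\begin{equation}\label{eq:newton}
 g(-u)-\beta d=M\big(g(u)+\alpha d\big)+\tau q .
\end{equation}
The matrix $K=\diag(\beta)+M\diag(\alpha)$ of this system is invertible, since
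$\langle\alpha d,Kd\rangle\ge\sum_i\alpha_i\beta_id_i^2$. A \emph{Newton step}
replaces $u$ with $u+d$, which is the geodesic update $w\leftarrow w\exp(d)$, and
then clips each coordinate to the box
$\mathcal B:=\{u:\|u-\bar u\|_\infty\le1/10\}$.

\begin{lem}\label{lem:center}
If $u$ and $\hat u(\tau)$ lie in $\mathcal B$, then a Newton step divides the
distance from $u$ to $\hat u(\tau)$ by at least four in the norm
$\|\delta\|_*:=(\sum_i\alpha_i\beta_i\delta_i^2)^{1/2}$.
\begin{proof}
Let $\hat u=\hat u(\tau)$ and $\delta=\hat u-u$. By the mean value theorem and
Lemma~\ref{lem:scalar}(d),
\[
 g(\hat u)-g(u)=\alpha\xi\delta,\qquad g(-\hat u)-g(-u)=-\beta\psi\delta,
\]
for vectors $\xi,\psi$ with entries in $[\exp(-0.1),\exp(0.1)]\subset[0.89,1.11]$.
Subtracting~\eqref{eq:lcp} at $\hat u$ from~\eqref{eq:newton} yields
$-\beta(d-\psi\delta)=M(\alpha(d-\xi\delta))$. By Lemma~\ref{lem:monotone},
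\[
 \sum_i\alpha_i\beta_i(d_i-\xi_i\delta_i)(d_i-\psi_i\delta_i)\le0,
 \quad\text{that is,}\quad
 \big\|d-\tfrac12(\xi+\psi)\delta\big\|_*\le\big\|\tfrac12(\xi-\psi)\delta\big\|_* .
\]
Hence $\|d-\delta\|_*\le0.22\|\delta\|_*$. Clipping moves no coordinate away from
$\hat u$.
\end{proof}
\end{lem}

\begin{prop}\label{prop:track}
Given $(\net,\sigma)$, one can compute $\tilde v$ with
$\|\tilde v-v(t)\|_\infty\le\eta$ in time $\softO(t)$.
\begin{proof}
At $\tau=0$ we have $v=0$, so each coordinate of $\hat u(0)$ solves a known
scalar equation~\eqref{eq:delta}. Increase $\tau$ to $t$ in $40t$ equal steps.
If $\bar u$ is within $1/20$ of the previous point of the path, then
by~\eqref{eq:uspeed} the next point lies in $\mathcal B$. The weights
$\alpha_i\beta_i$ lie in $[\eta/2,4]$ by Lemma~\ref{lem:scalar}(d). So
$\bigO(\log m)$ Newton steps from $\bar u$ reach any fixed inverse-polynomial
accuracy in the maximum norm. Each step takes time $\softO(1)$, and the final
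iterate determines $\tilde v$; see Appendix~\ref{sec:appendix}.
\end{proof}
\end{prop}

\section{Split-and-repair algorithm}\label{sec:alg}
\begin{figure}[t]
\small
\begin{minipage}[t]{.48\linewidth}
\begin{tabbing}
\quad\=\quad\=\kill
\textbf{Procedure} {\tt rank}$(\net)$\\
\>\textbf{if} $\net$ has no gates, \textbf{return} $\emptyset$\\
\>$z\leftarrow{\tt split}(\net)$\\
\>make $\defect(z)$ exchanges so that $S(z)=z$\\
\>$\rho^\pm\leftarrow{\tt rank}(\net^\pm)$, in parallel\\
\>$\rho\leftarrow$ stack $\rho^+$ above $\rho^-$\\
\>\textbf{for} each exchange, in reverse order\\
\>\>undo it and repair $\rho$\\
\>\textbf{return} $\rho$
\end{tabbing}
\end{minipage}\hfill
\begin{minipage}[t]{.48\linewidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{Procedure} {\tt split}$(\net)$\\
\>$\sigma\leftarrow0$\\
\>\textbf{while} some wire is free\\
\>\>compute $\tilde v$ by Proposition~\ref{prop:track}\\
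\>\>$(\theta_1,\theta_2)\leftarrow(-t/4,0)$ or $(0,t/4)$, whichever\\
\>\>\>contains $\tilde v_e$ for fewer free wires $e$\\
\>\>pin each free $e$ with $\tilde v_e\ge\theta_2$ to $+1$\\
\>\>pin each free $e$ with $\tilde v_e\le\theta_1$ to $-1$\\
\>\textbf{return} $\sigma$
\end{tabbing}
\end{minipage}
\caption{The ranking algorithm (left) and its rounding procedure (right). All
recursive calls use the same parameters $m$ and $t$.}\label{fig:alg}
\end{figure}

The procedure {\tt rank} (Figure~\ref{fig:alg}) uses two operations on networks.
An \emph{exchange} swaps the heads of two wires. It increases the index by at most
one. For $z\in\{\pm1\}^E$, call a wire $e$ a \emph{defect} if $z_e=1$ and
$S(z)_e=-1$, and let $\defect(z)$ be the number of defects. Since $S$ preserves
sums, equally many wires have $z_e=-1$ and $S(z)_e=1$. We pair the two kinds and
exchange their heads, leaving the values at all ports unchanged. After these
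$\defect(z)$ exchanges, $z$ is a fixed point of the new network.

The second operation cuts a network along a Boolean fixed point $z$. Call a gate
\emph{mixed} if $z_a\ne z_b$. At each mixed gate, join the positive input to the
high output and the negative input to the low output, and delete the gate. Closed
loops that contain no remaining gate are set aside. What is left is a network
$\net^+$ of positive wires and a network $\net^-$ of negative wires.

\begin{lem}\label{lem:stack}
Let $z$ be a Boolean fixed point of $\net$. Then $\nu(\net^\pm)\le\nu(\net)$.
Further, rankings of $\net^+$ and $\net^-$ give a ranking of $\net$ in time
$\softO(1)$.
\begin{proof}
A positive low wire of $\net$ leaves a gate with two positive inputs. So a gate of
$\net^+$ that has a low input in $\net$ still has one in $\net^+$. This proves the
bound for $\net^+$. For $\net^-$, interchange high and low and use the second
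description of the index. To \emph{stack} the rankings, give each wire of $\net$
the value of the joined wire that contains it, and give each loop that was set
aside any value. Then add a constant on the positive wires so that their values
exceed those of all negative wires. The result is a ranking, and pointer jumping
computes it.
\end{proof}
\end{lem}

Call a network with $k$ gates \emph{admissible} if $k\le t^3$ or
$\nu(\net)\le t^2/(300\Lambda)$. The analysis rests on two further lemmas, which
are proved in the next two sections. The first says that {\tt split} finds a
balanced cut with few defects.

\begin{lem}[Splitting]\label{lem:split}
Let $\net$ be admissible with $k\ge1$ gates. Then {\tt split} runs in time
$\softO(t)$ and returns $z\in\{\pm1\}^E$ with $\defect(z)=\bigO(t\log m)$. At
least $k/320$ gates have a positive input, and at least $k/320$ gates have a
negative input.
\end{lem}
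\noindent The second says that rankings can be maintained under exchanges.
\begin{lem}[Repair]\label{lem:repair}
Let $\net'$ be obtained from $\net$ by one exchange. Given a ranking of $\net$,
one can compute a ranking of $\net'$ in time $\softO(1)$.
\end{lem}

\begin{thm}[Main Result]\label{thm:main}
Every network with at most $m$ gates and index $\nu$ has a ranking, and one can
be computed in time $\softO(1+\min\{\sqrt\nu,m^{1/3}\})$.
\begin{proof}
Enlarge $m$ to a sufficiently large constant if necessary, and run {\tt rank} with
\[
 t=\Big\lceil\max\big\{C_0\Lambda^3,\ \min\{m^{1/3},\sqrt{600\Lambda\nu}\}\big\}\Big\rceil .
\]
As long as the networks are admissible, Lemma~\ref{lem:split} shows that each
recursive call has at most $319/320$ of the gates of its parent. The recursion
then has depth $\bigO(\log m)$.

We check admissibility by induction on the depth. It is automatic if $t^3\ge m$.
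Otherwise $\nu\le t^2/(600\Lambda)$. Each level of the recursion raises the index
by $\bigO(t\log m)$, by Lemmas~\ref{lem:stack} and~\ref{lem:split}, with a constant
that does not depend on $C_0$. The total increase is $\bigO(t\log^2m)$. This is at
most $t^2/(600\Lambda)$ when $C_0$ is large, because $t\ge C_0\Lambda^3$.

Lemmas~\ref{lem:stack} and~\ref{lem:repair} now show that the output is a ranking.
Each call spends time $\softO(t)$ in {\tt split} and makes $\bigO(t\log m)$
repairs. The calls at one level run in parallel and have at most $m$ gates in
total. So the running time is $\softO(t)$.
\end{proof}
\end{thm}

\section{Pressure and rounding}\label{sec:split}
This section proves the splitting lemma. Fix an admissible network and an iteration
of {\tt split} that starts with the pinning $\sigma$. Write $v=v(t)$ and $y=y(t)$.
For a gate $\gamma$, let $\Delta_\gamma:=v_a-v_b$, $r_\gamma:=r_\mu(\Delta_\gamma)$ and
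$\kappa_\gamma:=\kappa_\mu(\Delta_\gamma)$. By Proposition~\ref{prop:speed} and
Lemma~\ref{lem:scalar}(b),
\begin{equation}\label{eq:range}
 \|v\|_\infty\le t,\qquad\|y\|_\infty\le t+2,\qquad
 r_\gamma=\frac{\kappa_\gamma}{|\Delta_\gamma|+r_\gamma}\ge\frac{\mu}{4t+4}.
\end{equation}
Let $I:=[-t/2,t/2]$, let $\chi$ be the projection of $\R$ onto $[-3t/4,3t/4]$, and
let $\epsilon:=2\eta t$. Assumption~\ref{ass:par} gives $t\ge4\Lambda+16$,
$r_\gamma\ge2\eta+\epsilon$ and $2k\epsilon t\le4/m^2$. On free wires, heads and
tails nearly agree unless they are close to $\pm t$.

\begin{lem}\label{lem:wall}
Let $e$ be free. Then $v_e$ lies between $0$ and $y_e$. If $|y_e|\le3t/4$, then
$|v_e-y_e|\le\epsilon$; otherwise $|v_e|\ge3t/4-\epsilon$. In particular,
$|\chi(v_e)-\chi(y_e)|\le\epsilon$.
\begin{proof}
The function $c_t$ is odd. It is nondecreasing because $p_\eta$ is convex, and it
is $1$-Lipschitz by~\eqref{eq:clip}. This gives the first claim. If
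$|y_e|\le3t/4$, then $\pm y_e-t\le-\Lambda$. By Lemma~\ref{lem:scalar}(c), both
numbers $p_\eta(\pm y_e-t)$ lie in $(0,4\eta/\Lambda]$. Hence
$|v_e-y_e|\le\eta+\eta t\le\epsilon$. The remaining case follows by monotonicity.
\end{proof}
\end{lem}

\begin{lem}\label{lem:inv}
In every iteration, if a low wire is pinned to $+1$, then both inputs of the gate
that it leaves are pinned to $+1$.
\begin{proof}
This holds for $\sigma=0$. Suppose that the present iteration pins a free low wire
$l$ to $+1$. Then $v_l\ge\theta_2-\eta$, so $y_l\ge\theta_2-\eta-\epsilon$ by
Lemma~\ref{lem:wall}. Each input $a$ of its gate $\gamma$ has
$v_a\ge y_l+r_\gamma\ge\theta_2+\eta>0$. If $a$ is free, it is pinned to $+1$ in this
iteration. If it is already pinned, then $v_a=t\sigma_a>0$.
\end{proof}
\end{lem}

\subsection{Pressure along the central path}
We now distribute the complementarity products over the possible rounding
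thresholds. Write $(\cdot)_+$ for the positive part.
\begin{defn}
The \emph{pressure} at level $\theta\in\R$ is
$\pi(\theta):=\sum_\gamma\pi_\gamma(\theta)$, where
\[
 \pi_\gamma(\theta):=(y_h-\theta)_++(y_l-\theta)_+-(v_a-\theta)_+-(v_b-\theta)_+ .
\]
\end{defn}
\noindent The graph of $\pi_\gamma$ is a trapezoid with base $[y_l,y_h]$, height
$r_\gamma$, and top of length $|\Delta_\gamma|$. Consequently
\begin{equation}\label{eq:trap}
 \pi_\gamma\ge0,\qquad\int_\R\pi_\gamma=\kappa_\gamma,\qquad
 \pi(\theta)=\sum_{e\in E}\big[(y_e-\theta)_+-(v_e-\theta)_+\big].
\end{equation}
Call $\gamma$ \emph{interior} if $[y_l,y_h]$ meets $I$. The next lemma is the
only place where the index enters the estimates.

\begin{lem}\label{lem:pressure}
There is a set $H$ of gates with $\sum_{\gamma\in H}\kappa_\gamma\le\mu k/80$ such that
$\kappa_\gamma\le4\mu$ for every interior gate outside $H$. In particular,
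$\int_I\pi\le5t^3$.
\begin{proof}
If $\mu=1$, take $H=\emptyset$ and use Lemma~\ref{lem:scalar}(b). Otherwise
$\mu k=t^3$ and $\nu:=\nu(\net)\le t^2/(300\Lambda)$. Let $H$ be the set of interior
gates with $|\Delta_\gamma|<\Lambda$. Lemma~\ref{lem:scalar}(c) covers the other
interior gates.

At each gate choose an input $a$, taking a low wire whenever possible. Then
$\chi(v_a)-\chi(y_l)\ge0$. For $\gamma\in H$, all four values at the gate are within
$\Lambda+4$ of $I$, so $\chi$ fixes them and $\chi(v_a)-\chi(y_l)\ge r_\gamma$. Sum
over all gates. Exactly $k-\nu$ low wires are chosen, and each such wire $e$
contributes $\chi(v_e)-\chi(y_e)$. This is at most $\epsilon$ if $e$ is free and at
most zero if $\sigma_e=-1$. If $\sigma_e=1$, it is zero, since $y_e\ge t-2$ by
Lemma~\ref{lem:inv}. The other $2\nu$ terms are each at most $3t/4$. Therefore
$\sum_{\gamma\in H}r_\gamma\le\frac32t\nu+1$. On $H$ we have
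$\kappa_\gamma\le2\Lambda r_\gamma$, so
\[
 \sum_{\gamma\in H}\kappa_\gamma\le3\Lambda t\nu+2\Lambda\le\frac{t^3}{100}+2\Lambda
 \le\frac{t^3}{80}.
\]
In both cases,~\eqref{eq:trap} gives $\int_I\pi\le4\mu k+\mu k/80\le5t^3$.
\end{proof}
\end{lem}

When nothing is pinned, the pressure is almost constant on $I$. Since few gates
can carry much of it, the gates must spread out.

\begin{lem}\label{lem:balance}
If $\sigma=0$, then at least $k/320$ gates have an input with $v_a\ge3t/8-2$, and
at least $k/320$ gates have an input with $v_a\le-3t/8+2$.
\begin{proof}
We use the last formula of~\eqref{eq:trap} and Lemma~\ref{lem:wall}. For any
$\theta$, the term of a wire $e$ is at most $(y_e-v_e)_+$, which is its term at
$\theta=0$. Thus $\pi(\theta)\le\pi(0)$. Since $\pi$ vanishes outside $[-t-2,t+2]$
and $\kappa_\gamma\ge\mu/2$, we get $\pi(0)\ge\mu k/(4t+8)$.

Now let $\theta\in I$. If $|y_e|>3t/4$, the term of $e$ equals its term at level
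zero. Otherwise these two terms differ by at most $\epsilon$. So
$\pi(\theta)\ge\pi(0)-2k\epsilon$. For $J=[3t/8,t/2]$, it follows that
\[
 \int_J\pi\ge\frac t8\Big(\frac{\mu k}{4t+8}-2k\epsilon\Big)\ge\frac{\mu k}{40}.
\]
By Lemma~\ref{lem:pressure}, the gates of $H$ supply at most $\mu k/80$ of this
integral, and every other gate supplies at most $4\mu$. So at least $k/320$ gates
supply a positive amount. Each has $y_h\ge3t/8$ and hence an input of value at
least $3t/8-2$. The same argument applies to $-J$.
\end{proof}
\end{lem}

\subsection{Comparison with Boolean points}
A vector $z\in\{\pm1\}^E$ \emph{solves} a pinning $\zeta$ if $z_e=\zeta_e$ on the
pinned wires and $z_e=S(z)_e$ on the free wires. A solution exists because $S$ is
monotone; we never need to compute it. All defects of a solution are pinned to
$+1$. Let $\defect(\zeta)$ be the least number of defects of a solution. Then
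$\defect(0)=0$, and the notation agrees with the earlier one when no wire is free.

We measure the disagreement between a sign $\varsigma$ and a value $\omega$ by
$\ell_\theta(\varsigma,\omega):=(\varsigma(\theta-\omega))_+$. The pressure bounds the
total disagreement at the tails of pinned wires.

\begin{lem}\label{lem:compare}
Let $\zeta$ be a pinning that agrees with $\sigma$ wherever $\sigma\ne0$. Let
$\theta\in I$ satisfy $\zeta_e(v_e-\theta)\ge0$ for all $e$. If $z$ solves $\zeta$, then
\[
 \sum_{e:\,\zeta_e\ne0}\ell_\theta\big(S(z)_e,y_e\big)\le\pi(\theta)+1 .
\]
\begin{proof}
Let $z'=S(z)$. We use the identity
$2\ell_\theta(\varsigma,\omega)=|\omega-\theta|-\varsigma(\omega-\theta)$. Since a gate
$\gamma$ preserves sums,
\[
 |y_h-\theta|+|y_l-\theta|-|v_a-\theta|-|v_b-\theta|=2\pi_\gamma(\theta).
\]
We also have
\[
 z'_h(y_h-\theta)+z'_l(y_l-\theta)\ge z_a(v_a-\theta)+z_b(v_b-\theta).
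\]
Indeed, the two sides are equal if $z_a=z_b$. Otherwise the left side is
$y_h-y_l\ge|v_a-v_b|$. Subtracting and summing over the gates gives
\[
 \sum_{e}\ell_\theta(z'_e,y_e)-\sum_e\ell_\theta(z_e,v_e)\le\pi(\theta).
\]
If $\zeta_e\ne0$, then $\ell_\theta(z_e,v_e)=0$ by hypothesis. If $\zeta_e=0$, then
$z'_e=z_e$ and $e$ is free in $\sigma$. By Lemma~\ref{lem:wall}, either
$|v_e-y_e|\le\epsilon$ or $v_e$ lies between $\theta$ and $y_e$. In both cases
$\ell_\theta(z_e,y_e)\ge\ell_\theta(z_e,v_e)-\epsilon$. Since $2k\epsilon\le1$, the claim
follows.
\end{proof}
\end{lem}

\begin{lem}\label{lem:step}
The pinning $\bar\sigma$ at the end of the iteration satisfies
$\defect(\bar\sigma)\le\defect(\sigma)+3072\,t$.
\begin{proof}
Let $z$ solve $\sigma$ with $\defect(\sigma)$ defects, and let $\bar z$ solve
$\bar\sigma$. Put $B=t/16$, so that $\theta_2-\theta_1=4B$. We count the defects $e$
of $\bar z$ that are not defects of $z$. They have $\bar\sigma_e=1$ and
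$S(\bar z)_e=-1$, and they are of two kinds.

First suppose that $y_e\ge\theta_2-B$. For $\theta\in[\theta_1+B,\theta_1+2B]$, we have
$\ell_\theta(S(\bar z)_e,y_e)\ge B$, and Lemma~\ref{lem:compare} applies with
$\zeta=\bar\sigma$.

Next suppose that $y_e<\theta_2-B$. A wire pinned to $+1$ in this iteration has
$y_e\ge\theta_2-\eta-\epsilon$, so $e$ was pinned earlier. As it is not a defect of
$z$, we have $S(z)_e=1$. For $\theta\in[\theta_2,\theta_2+B]$, we get
$\ell_\theta(S(z)_e,y_e)\ge B$, and Lemma~\ref{lem:compare} applies with
$\zeta=\sigma$.

Both intervals lie in $I$ and have length $B$. Integrating over them and using
Lemma~\ref{lem:pressure} shows that each kind has at most
$(5t^3+B)/B^2\le1536\,t$ members.
\end{proof}
\end{lem}

\subsection{Proof of Lemma~\ref{lem:split}}
The two candidate intervals in {\tt split} are disjoint, so each iteration pins at
least half of the free wires. There are thus $\bigO(\log m)$ iterations, each taking
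time $\softO(t)$ by Proposition~\ref{prop:track}. Since $\defect(0)=0$,
Lemma~\ref{lem:step} shows that the output has $\bigO(t\log m)$ defects. Finally,
$3t/8-2-\eta>t/4$. So the first iteration pins the inputs given by
Lemma~\ref{lem:balance} to $+1$ and $-1$, respectively, and pins are never changed.
\qed

\section{Rotations and repair}\label{sec:repair}
A \emph{cycle} is a closed directed walk that repeats no wire. Given a partition of
$E$ into cycles, form a digraph on the cycles with one arc for each gate. The arc
leads from the cycle that uses the low port to the cycle that uses the high port.
Call the partition \emph{acyclic} if this digraph has no directed cycle and no loop.

Rankings and acyclic partitions carry the same information. Given a ranking, join
the larger input of each gate to the high output and the smaller input to the low
output. The ranking is constant on the resulting cycles and increases along arcs,
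so the partition is acyclic. Conversely, given an acyclic partition, assign to the
wires of each cycle the number of cycles from which it is reachable. This is a
ranking. Both conversions take time $\softO(1)$, by pointer jumping and transitive
closure. The cycles play the role of the rotations of a stable marriage instance.

To repair a partition, we splice some of its cycles into one long walk, cut this
walk at the exchanged wires, and decompose it again.

\subsection{Tours}
Fix an acyclic partition and a wire $e$ on a cycle $C_0$. The \emph{tour from $e$} is
the following depth-first search. Start in the middle of $e$ and go once around $C_0$.
Whenever the current cycle is about to leave a gate by the low port, check whether
the cycle using the high port has been entered. If it has not, first go once around
it, starting at that high port and applying the same rule recursively. The tour is
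a closed walk. It traverses each wire of each cycle reachable from $C_0$ exactly
once, and no other wires. The two halves of $e$ are its first and last steps.

\begin{lem}\label{lem:tour}
Whenever the tour leaves a gate by the low port, it has already left that gate by
the high port. Further, the tour can be computed in time $\softO(1)$.
\begin{proof}
Suppose that the tour is on a cycle $C$ and reaches a gate with arc $C\to C'$. Every
cycle that has been entered but not finished can reach $C$. By acyclicity, $C'$ is
not such a cycle. So $C'$ is either finished already or is traversed now. This
proves the first claim. For the same reason, all cycles reachable from a finished
cycle are finished.

Now fix a cycle $D$ reachable from $C_0$. Suppose that the tour has just entered
$C\ne D$, that $D$ is reachable from $C$, and that $D$ has not been entered. Consider
the first gate along $C$, counted from the point of entry, whose arc $C\to C'$ leads
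to a cycle from which $D$ is reachable. The excursions at earlier gates cannot reach
$D$. So $D$ has not been entered when the tour arrives at this gate. Hence $C'$ is not
finished, and the tour enters it here.

The chain of nested cycles from $C_0$ to $D$ is therefore found by iterating a map on
entry points, and this map depends only on $D$ and the reachability relation.
Pointer jumping finds the chains for all $D$ in parallel. Give a wire of $D$ the
address $(i_0,\dots,i_j)$. Here $i_0,\dots,i_{j-1}$ count the wires traversed on the
successive cycles of the chain before the next cycle is entered, and $i_j$ is the
position of the wire on $D$, counted from the entry. The tour lists the wires in
lexicographic order of their addresses, with prefixes first. Sorting finishes the
computation.
\end{proof}
\end{lem}

\subsection{Proof of Lemma~\ref{lem:repair}}
Let $e\ne f$ be the exchanged wires, and take the acyclic partition of the given
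ranking $\rho$. Suppose first that the cycles of $e$ and $f$ are distinct and that
neither is reachable from the other. The exchange merges them into one cycle.
Identifying two such vertices of an acyclic digraph leaves it acyclic, so we are
done.

Otherwise, we may assume that $f$ lies on the tour from $e$. Cut the tour in the
middle of $f$. The first part $W_1$ runs from the head of $e$ to the tail of $f$, and
the second part $W_2$ runs from the head of $f$ to the tail of $e$. In $\net'$, the two
new wires close $W_1$ and $W_2$ into separate closed walks. Put a marker node in the
middle of each new wire, and let each walk begin and end at its marker.

We now erase loops, first along $W_1$ and then along $W_2$. That is, we follow the
walk and maintain a path from the marker that repeats no node. When the walk
arrives at a node of this path, we remove the loop just closed and append it to a
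list. The return to the marker removes the last loop. After both walks, append the
cycles that the tour did not enter, in order of decreasing $\rho$. The list is a
partition of the wires of $\net'$ into cycles.

We claim that at each gate, the cycle using the high port comes strictly earlier in
the list than the cycle using the low port. Suppose that the low port is on the tour,
and consider the moment just before the tour leaves through it. The maintained path
ends at this gate and repeats no node, so it does not contain the high port. By
Lemma~\ref{lem:tour}, that port has been traversed. Hence it belongs to a loop that
is already on the list. Suppose instead that the low port is not on the tour. Then
the high port is either on the tour or on an unentered cycle with larger $\rho$. This
proves the claim, so the partition is acyclic.

It remains to erase the loops in parallel. The path maintained after $j$ steps of a
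walk is obtained from the marker by repeating one rule: go to the last visit of the
current node among the first $j$ steps, and take the next wire. Pointer jumping
computes these paths for all $j$ at once. Comparing consecutive paths gives the
loops and their order. The total time is $\softO(1)$.
\qed

\section{Stable matchings and comparator circuits}\label{sec:app}
We recall the standard encoding of stable marriage~\cite{sub,feder}. Take one gate
for each edge of $G$. Each agent has a \emph{line} of wires that passes through the
gates of its edges, from the most preferred to the least preferred. Men's lines
leave gates by the low port, and women's lines leave by the high port. The first wire
of a line is its \emph{source} and the last is its \emph{sink}.

To obtain a network, feed the $n$ sinks into Batcher's sorting network~\cite{batcher},
which has $\bigO(n\log^2n)$ gates and can be built in time $\softO(1)$. If there are
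$n_1$ men, use the $n_1$ largest outputs as the men's sources and the other outputs as
the women's sources. Call the result $\net_G$. Call a Boolean fixed point
\emph{proper} if it equals $+1$ on the men's sources and $-1$ on the women's sources.

\begin{lem}\label{lem:encode}
The proper fixed points of $\net_G$ are in bijection with the stable matchings of
$G$. The least one corresponds to the man-optimal matching.
\begin{proof}
Let $z$ be proper. The values on the two lines through a gate change only if the man
enters with $+1$ and the woman enters with $-1$, in which case both change. Let
$\match$ be the set of edges at which this happens. Each line changes at most once, so
$\match$ is a matching. A line enters a gate with its source value exactly when its
agent has no better partner in $\match$. So an edge at which neither agent has a
better partner belongs to $\match$, which is~\eqref{eq:stable}.

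Conversely, given a stable matching, let each line change its value at the gate of its
matched edge. By~\eqref{eq:stable}, the equations at the gates of $G$ hold. These gates
preserve sums, so exactly $n_1$ sinks are positive, and the sorting network returns the
required source values. The two constructions are inverse to each other. Finally,
shorter positive segments on the men's lines mean better partners.
\end{proof}
\end{lem}

\begin{thm}\label{thm:marriage}
The man-optimal stable matching can be computed in time
$\softO(\min\{\sqrt n,m^{1/3}\})$.
\begin{proof}
The network $\net_G$ has $\softO(m)$ gates, as $n\le2m$. Every gate of $G$ that is not
first on a man's list has a low input, so $\nu(\net_G)=\softO(n)$.
Theorem~\ref{thm:main} gives a ranking within the stated time. By Lemma~\ref{lem:cnf},
the Boolean fixed points are then the solutions of $\softO(m)$ known implications
between pairs of wires. Let $z$ be positive exactly on the wires reachable from the
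men's sources by implications. This is the least fixed point that is positive on those
sources. It lies below the proper fixed points, which exist by~\cite{gs}, so it is
proper. A transitive closure computes $z$, and Lemma~\ref{lem:encode} applies.
\end{proof}
\end{thm}

The remaining applications use the fact that a satisfying assignment of a 2-CNF formula
can be found, or shown not to exist, in polylogarithmic time~\cite{cl}. In the
\emph{stable roommates} problem, we seek a matching that satisfies~\eqref{eq:stable} in
a graph that need not be bipartite. The \emph{lexicographically first maximal matching}
is the matching built greedily from a given order of the edges. A \emph{comparator
circuit} is an acyclic circuit of gates $(a,b)\mapsto(\max\{a,b\},\min\{a,b\})$ on
Boolean values, in which every output is used at most once.

\begin{cor}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
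\item A stable roommates instance with $n$ agents and $m$ edges can be solved, or shown
to have no solution, in time $\softO(\min\{\sqrt n,m^{1/3}\})$.
\item The lexicographically first maximal matching of a graph with $n$ vertices and $m$
edges can be computed in time $\softO(\min\{\sqrt n,m^{1/3}\})$.
\item A comparator circuit with $m$ gates can be evaluated in time $\softO(m^{1/3})$.
\end{enumerate}
\begin{proof}
For (a), replace each agent with a man and a woman who have its preferences over the
opposite copies. The solutions are the stable matchings of this double cover that are
symmetric under interchange of the copies. A proper fixed point gives a symmetric matching
exactly when the corresponding wires on the two lines of each agent have opposite values.
Add these conditions, and the source values, to the implications of Lemma~\ref{lem:cnf}.
The result is a 2-CNF formula.

For (b), let all agents rank their edges in the given order. Induction on that order shows
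that the greedy matching is the only matching that satisfies~\eqref{eq:stable}. Apply (a).

For (c), discard the lines that meet no gate, leaving at most $2m$. Close the circuit with
a sorting network as above, sending the largest outputs to the inputs whose value is $+1$.
The evaluation of the circuit extends to the unique Boolean fixed point with the given
input values. Theorem~\ref{thm:main} and Lemma~\ref{lem:cnf} reduce finding it to a 2-CNF
formula.
\end{proof}
\end{cor}

\appendix
\section{Appendix}\label{sec:appendix}
We first verify the scalar estimates of Section~\ref{sec:geo}.

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Write $g=g_\lambda$ and $w=\exp(u)$. Then
\[
 g'(u)=\lambda w+\frac{w}{1+w},\qquad g''(u)=\lambda w+\frac{w}{(1+w)^2},
\]
so $0<g''\le g'$. The derivative $p_\lambda'=g'(u)/(g'(u)+g'(-u))$ therefore lies in
$(0,1)$ and increases with $u$. This proves (a).

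By symmetry, we may now assume that $u\ge0$. Both $r_\lambda=g(-u)$ and $g'(-u)$ lie in
$[1/(2w),2/w]$. Also,
\[
 \lambda w\le g(u)\le\lambda w+1+u,\qquad\lambda w\le g'(u)\le\lambda w+1 .
\]
Multiplying these bounds and using $1+u\le w$ proves (b) and (d).

For (c), let $\Delta\ge5L$ with $L=\log(4/\lambda)>1$. If $u\ge2L$, then
$1+u\le2\sqrt w$ gives $\kappa_\lambda\le2\lambda+4/\sqrt w\le3\lambda$. If $u<2L$,
then~\eqref{eq:delta} gives $\lambda w\ge\Delta-u>3L>1+u$. Hence $g(u)\le2\lambda w$ and
$\kappa_\lambda\le4\lambda$.
\end{proof}

We next confirm that the steps in Proposition~\ref{prop:track} can be carried out with
$\bigO(\log m)$ bits of precision. On the central path with $\tau\le t$, every difference
$x_i-s_i$ has size at most $2t+2$. By~\eqref{eq:delta}, $\exp|u_i|\le m^{\bigO(1)}$ on all
boxes $\mathcal B$ that occur. Hence $g(\pm u)$, $\alpha$, $\beta$ and the reciprocals of
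$\alpha$ and $\beta$ are polynomially bounded, as are the entries of $M$ and $q$. The
inequality $\langle\alpha d,Kd\rangle\ge\frac\eta2\|d\|_2^2$ shows that $\|K^{-1}\|$ is
polynomially bounded too.

It follows that rounding the data of~\eqref{eq:newton} to $\bigO(\log m)$ bits changes $d$
by at most any prescribed inverse polynomial. The rounded data are computed in
polylogarithmic time, with bisection used for $\hat u(0)$. Rational linear systems,
including the one that defines $M$ and $q$, are solved exactly in polylogarithmic
time~\cite{berkowitz}. We round each iterate again. Since Lemma~\ref{lem:center} is a
contraction, the errors made with one base point sum geometrically. They do not accumulate
from one value of $\tau$ to the next, because each new box only has to contain the next
point of the path. Finally, $v$ is a linear function of $(g(u),\tau)$ with polynomially
bounded coefficients. So inverse-polynomial accuracy in $\hat u(t)$ gives accuracy $\eta$
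in $v(t)$.

\end{document}
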